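\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}

\title{Groups of asymptotically prescribed intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha=0.7674\ldots$ be the growth exponent of the first Grigorchuk group.
For every concave sublinear function $\ph$ growing faster than $n^\alpha\log n$,
we construct a finitely generated group whose ball of radius $n$ has
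$e^{(1+o(1))\ph(n)}$ elements. Earlier constructions prescribe the logarithm of
the growth only up to a constant factor. We also show that an increasing
function with $f(Cn)\ge e^{n^\alpha}f(n)$ is equivalent to the growth function
of a group if and only if it is equivalent to a log-concave function. Finally,
we remove the technical conditions from the oscillation theorem of Kassabov and
Pak, and bring its two upper functions within a factor of two of each other.
\end{abstract}

\maketitle

\section{Introduction}

Which functions count the elements in the balls of a finitely generated group?
Ever since Grigorchuk found groups of \emph{intermediate growth}~\cite{Gri1},
progress on this question has been measured in two ways: by the range of
functions that can be realized, and by the precision with which they are
realized. This paper is about precision.

Let $\gamma_\Gamma^S(n)$ be the number of elements of $\Gamma=\langle S\rangle$
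of word length at most~$n$. Write $f\sim g$ if $f(n)\le g(Cn)$ and
$g(n)\le f(Cn)$ for some $C$ and all large~$n$. Throughout the paper,
$$
\eta+\eta^2+\eta^3=2,\qquad \lambda=2/\eta\approx2.4675,\qquad
\alpha=\log 2/\log\lambda\approx0.7674 .
$$
The number $\alpha$ is the growth exponent of the first Grigorchuk
group~\cite{Bar,EZ}. No group of intermediate growth with a smaller exponent is
known~\cite{Gri2}. Above this threshold there are three general realization
theorems.

Kassabov and Pak~\cite{KP} take four functions $f_1,f_2,g_1,g_2$, subject to six
conditions. They build a group whose growth stays between $g_2$ and $f_1$, and is
infinitely often above $f_2$ and infinitely often below~$g_1$
(see also~\cite{Bri}). Bartholdi and Erschler~\cite{BE2} obtain
$\gamma_\Gamma\sim f$ whenever
\begin{equation}\label{eq:BE}
f(2t)\le f(t)^2\le f(\lambda t)\quad\text{for all large }t.
\end{equation}
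Zheng~\cite[Theorem~1.4]{Zhe} covers the widest range. For every nondecreasing,
subadditive and sublinear $\ph$ with $\ph(n)\ge n^\alpha$, she constructs a
group with
\begin{equation}\label{eq:Zheng}
\ph(n)/C\ \le\ \log\gamma_\Gamma^S(n)\ \le\ C\,\ph(n).
\end{equation}

Our \textbf{Main Theorem} (Theorem~\ref{t:main}) replaces the constant $C$
in~\eqref{eq:Zheng} by $1+o(1)$, for every concave sublinear $\ph$ growing faster
than $n^\alpha\log n$. Here is a special case.

\begin{cor}[Exact growth]\label{c:exact}
For all $\alpha<\beta<1$ and $0<A_-\le A_+<\infty$, there is a group $\Gamma$
with a finite generating set $S$, such that
$$
\liminf_{n\to\infty}\frac{\log\gamma_\Gamma^S(n)}{n^\beta}=A_-
\quad\text{and}\quad
\limsup_{n\to\infty}\frac{\log\gamma_\Gamma^S(n)}{n^\beta}=A_+ .
$$
In particular, one can have $\gamma_\Gamma^S(n)=\exp\bigl((1+o(1))\,n^\beta\bigr)$.
\end{cor}

We know of no earlier group of intermediate growth for which
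$\log\gamma_\Gamma^S(n)$ has been determined up to a factor $1+o(1)$.

Bartholdi and Erschler ask for a description of all $\sim$-classes of growth
functions~\cite[\S1.4]{BE2}. The estimate~\eqref{eq:Zheng} determines the class
of $\gamma_\Gamma$ when $\ph(Cn)\ge2\ph(n)$ for some~$C$, but not when $\ph$ has
long stretches on which it is nearly constant. Our second result answers the
question for all functions that absorb a factor~$e^{n^\alpha}$.

\begin{cor}[Characterization of growth functions]\label{c:char}
Let $f:\N\to[1,\infty)$ be nondecreasing, and suppose that
\begin{equation}\label{eq:ast}\tag{$\ast$}
f(Cn)\ \ge\ e^{n^\alpha}f(n)\quad\text{for some $C$ and all large $n$.}
\end{equation}
Then $f$ is equivalent to the growth function of a finitely generated group if
and only if $f\sim e^{\ph}$ for some continuous concave nondecreasing $\ph$ with
$\ph(0)=0$.
\end{cor}

This contains the realization theorem of~\cite{BE2}
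(Example~\ref{ex:BE}). It also shows that submultiplicativity is \emph{not}
sufficient for realizability, even under~\eqref{eq:ast}
(Example~\ref{ex:stairs}).

Our third result returns to the setting of~\cite{KP}. It requires no regularity
of the functions at all.

\begin{thm}[Sharp Oscillation Theorem]\label{t:osc}
Let $\gamma_\omega$ be the growth function of a Grigorchuk group $\bG_\omega$ of
intermediate growth, with respect to its standard generators. Let $f,g$ be
functions on $\N$ such that $\log f(n)=o(n)$, $f(n)\ge\gamma_\omega(n)$ for all
large~$n$, and $\limsup g(n)/\gamma_\omega(n)=\infty$. Then there is a group with
four generators whose growth function $h$ satisfies:
\begin{enumerate}
\item $h(n)\le f(n)$ for all large $n$,
\item $h(n)>f(n)/2$ for infinitely many $n$,
\item $h(n)<g(n)$ for infinitely many $n$,
\item $h(n)\ge\gamma_\omega(n)$ for all $n$.
\end{enumerate}
\end{thm}

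The Main Theorem of~\cite{KP} follows by taking $f=f_1-1$ and $g=g_1$. Indeed,
its conditions (i)--(v) imply that $f_1$ is subexponential, that
$g_2\le\gamma_\omega=o(g_1)$, that $g_1=O(f_1)$, and that $f_2=o(f_1)$. So its gap
condition~(vi) can be dropped, and its requirement $f_2^3=o(f_1)$ can be weakened
to $2f_2<f_1$.

\smallskip

Section~\ref{s:main} contains the statement of the Main Theorem, examples and an
outline. After fixing notation in Section~\ref{s:def}, we study the Grigorchuk
recursion in Section~\ref{s:gri} and our groups in Section~\ref{s:blocks}.
Theorem~\ref{t:osc} is proved in Section~\ref{s:osc}, and
Corollary~\ref{c:char} in Section~\ref{s:conc}. The Main Theorem is proved in
Section~\ref{s:control}, except for one lemma which occupies
Section~\ref{s:lemma}. Section~\ref{s:fin} discusses the sources of the ideas and
what remains open.

\section{The Main Theorem}\label{s:main}

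\subsection{The statement}

\begin{defn}
A \emph{profile} is a continuous concave nondecreasing function
$\ph:[0,\infty)\to[0,\infty)$ with $\ph(0)=0$. It is \emph{sublinear} if
$\ph(t)=o(t)$.
\end{defn}

\begin{thm}[Main Theorem]\label{t:main}
Let $\ph$ be a sublinear profile such that $t^\alpha\log t=o(\ph(t))$. Then there
is a residually finite group $\Gamma$ with a finite symmetric generating set $S$,
such that
$$
\lim_{n\to\infty}\ \frac{\log\gamma_\Gamma^S(n)}{\ph(n)}\ =\ 1 .
$$
\end{thm}

A simpler form of the same construction gives up the constant in the radius, and
in exchange has a small \emph{additive} error. In this form there is a converse.

\begin{thm}[Concavity Theorem]\label{t:conc}\
\begin{enumerate}
\item For every group $\Gamma$ with a finite symmetric generating set $S$, there
is a profile $\ph$ such that
$\gamma_\Gamma^S(n)\le e^{\ph(n)}\le\gamma_\Gamma^S(3n)$ for all $n$.
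\item For every sublinear profile $\ph$, there is a residually finite group
$\Gamma$ with a finite generating set $S$, such that for some $C$ and all
large~$n$,
$$
\ph(n/C)\ \le\ \log\gamma_\Gamma^S(n)\ \le\ \ph(Cn)+Cn^\alpha .
$$
\end{enumerate}
\end{thm}

\subsection{Examples}

\begin{ex}
A positive sublinear function that is increasing and concave for large $t$ becomes
a profile once we make it linear on a long interval $[0,t_0]$. Thus the Main
Theorem applies to $t^\alpha\log^2t$, to $t/\log t$, and to $t/\log\log t$. It
also applies to $t^\beta(A+A'\sin\log\log t)$ with $\alpha<\beta<1$ and
$0\le A'<A$, which proves Corollary~\ref{c:exact}.
\end{ex}

\begin{ex}\label{ex:BE}
Let $f>1$ be nondecreasing and satisfy~\eqref{eq:BE}. The second inequality gives
$t^\alpha=O(\log f(t))$, and then~\eqref{eq:ast}. The first gives
$\log f(x)\le(1+2x/t)\log f(t)$ for all $x$ and all large~$t$. So the least
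concave majorant of $\log f$ is at most $3\log f(t)\le\log f(\lambda^2t)$ at~$t$,
and Corollary~\ref{c:char} realizes~$f$.
\end{ex}

\begin{ex}\label{ex:stairs}
Put $n_i=i!$ and $w_i=n_i^{9/10}$. Let $\psi(n)$ be the minimum of $\sum x_iw_i$
over integers $x_i\ge0$ with $\sum x_in_i\ge n$. The function
$f(n)=\exp(n^\alpha+\psi(n))$ is increasing and submultiplicative, and
satisfies~\eqref{eq:ast}. We claim that no group has growth equivalent to~$f$.

Since $w_i/n_i$ decreases, for large $i$ we have $\psi(2n_i)=2w_i$, and
$\psi=w_i$ on $[n_i',n_i]$, where $n_i'=\lceil i^{-1/10}n_i\rceil$. Suppose that
$f\sim e^\ph$ for a profile $\ph$, with constant~$C$. Then $\ph(Cn_i')\ge w_i$ and
$\ph(n_i/C)\le(1+o(1))w_i$. Hence the slope of $\ph$ to the right of $n_i/C$ is
$o(w_i/n_i)$, and $\ph(2Cn_i)\le(1+o(1))w_i$. This contradicts
$\ph(2Cn_i)\ge\log f(2n_i)\ge2w_i$.
\end{ex}

\subsection{A sketch of the construction and the proof}
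As in~\cite{KP} and~\cite{Zhe}, we attach copies of a finite group $H_k$ to the
vertices on level $k$ of the binary tree, and take a diagonal product over~$k$.
A word of length $n$ can perform about $\eta^kn$ operations on level~$k$. So this
level contributes to $\log\gamma(n)$ a term that is linear at first, and constant
once $H_k$ is exhausted. Every profile is roughly a sum of such terms.

There are three obstacles to making this exact. First, the available slopes
$\eta^k$ are too far apart. We take for $H_k$ a lamplighter group with lamps of
many prime orders, each exhausted at its own time, so that the slope decreases in
small steps. Second, the words that are best for one level need not be best for
another. We use the levels in consecutive triples, weighted by the hitting
probabilities of a random walk, and then one family of words is asymptotically
optimal for all triples at once. Third, the levels share finitely many
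generators. We place the triples so sparsely that only two of them are active at
any scale, and give consecutive triples different generators.

\section{Basic definitions and notation}\label{s:def}

We write $\Z_m=\Z/m\Z$. Logarithms are natural, and growth functions are extended
to real radii by rounding down. The letter $C$ stands for positive constants that
may change from line to line. They may depend on the profile and the group under
construction, but never on a radius or a level. For a profile $\ph$, we denote its
right derivative by~$\ph'$.

Let $V=\{1,b,c,d\}$ be the Klein four-group, let $E$ be a finitely generated
abelian group, and put
$$
B=V\times E,\qquad \cA=\langle a\mid a^2\rangle * B .
$$
For $g\in\cA$, let $|g|$ be the number of letters $a$ in the normal form of $g$.
Clearly $|gh|\le|g|+|h|$. We use two choices of $E$.
\begin{itemize}
\item In the \emph{finite case}, $E=E_0=\langle u_0\rangle\times\langle
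e_0\rangle=\Z_2\times\Z_2$.
\item In the \emph{infinite case}, $E=\prod_{r\in\Z_6}E_r$, where
$E_r=\langle u_r\rangle\times\langle e_r\rangle=\Z_2\times\Z$.
\end{itemize}
With $B_0$ the torsion subgroup of $B$, we fix the finite symmetric generating set
$$
S=B_0\ \cup\ B_0aB_0\ \cup\ \{e_r^{\pm1}\}.
$$
An element $g$ of $S$-length at most $n$ has $|g|\le n$.

A \emph{marked group} is a quotient $H$ of $\cA$, and $\gamma_H$ is its growth
function with respect to the image of~$S$. The \emph{diagonal product} of marked
groups $\cA/R_i$ is $\bigotimes_i\cA/R_i=\cA/\bigcap_iR_i$
(cf.~\cite[\S4]{KP}). A diagonal product of finite groups is residually finite.

\section{The Grigorchuk recursion}\label{s:gri}

\subsection{Sections}
Let $\chi:B\to\Z_2$ be the character with kernel $\langle d\rangle\times E$. Let
$\tau$ be the automorphism $b\mapsto c\mapsto d\mapsto b$ of $B$ that fixes $E$
pointwise. Define a homomorphism $\cA\to\cA\wr\Z_2$ by sending $a$ to the
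transposition of $\{0,1\}$, and
$$
\beta\ \longmapsto\ (\beta_0,\beta_1)=\bigl(a^{\chi(\beta)},\,\tau\beta\bigr)
\qquad\text{for }\beta\in B .
$$
Iterating it, we get a right action of $\cA$ on the levels $X_k=\{0,1\}^k$ of the
binary tree, and \emph{sections} $g_v\in\cA$ with $(gh)_v=g_vh_{v\cdot g}$ and
$g_{vw}=(g_v)_w$.

For a marked group $H$, let $F^k(H)$ be the quotient of $\cA$ by the elements
that act trivially on $X_k$ and whose sections on level $k$ are trivial in~$H$.
If $H$ is finite, so is $F^k(H)$. For $j\ge k$, the group $F^j(H)$ is a marked
quotient of $F^k(\cA)$.

\subsection{Contraction}
Put $N_k(g)=\sum_{v\in X_k}|g_v|$. What matters in the next lemma is that the
coefficient of $|g|$ in~\eqref{eq:contr} is exactly~$1$.

\begin{lemma}\label{l:contr}
For each $k\ge0$ there are $\theta_{k,0},\theta_{k,1},\theta_{k,2}\ge0$ with
sum~$1$, such that for all $g\in\cA$,
\begin{equation}\label{eq:contr}
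\sum_{i=0}^2\theta_{k,i}\,\eta^{-(k+i)}N_{k+i}(g)\ \le\ |g|+2\lambda^k .
\end{equation}
Moreover, $N_k(g)\le C(\eta^k|g|+2^k)$.
\end{lemma}

\begin{proof}
Each $N_j$ is subadditive. For $j\ge1$ we have $N_j(a)=0$, and
$N_j(\beta)=\chi(\tau^{j-1}\beta)\in\{0,1\}$ for $\beta\in B$. One of
$\beta,\tau\beta,\tau^2\beta$ lies in $\ker\chi$, so
$(N_1+N_2+N_3)(g)\le2(|g|+1)$. Summing this over the sections of $g$ on level $k$
gives
\begin{equation}\label{eq:three}
N_{k+1}(g)+N_{k+2}(g)+N_{k+3}(g)\ \le\ 2N_k(g)+2^{k+1}.
\end{equation}
Set $y_k=\eta^{-k}\bigl(N_k(g)-2^k/6\bigr)$, and $\pi_i=\eta^i/2$ for $i=1,2,3$.
Then $\sum\pi_i=1$, and \eqref{eq:three} says that $\sum_i\pi_iy_{k+i}\le y_k$.

Consider the random walk on $\Z$ that starts at $0$ and adds $i$ with
probability~$\pi_i$. Let $\theta_{k,i}$ be the probability that its first
position in $[k,\infty)$ is $k+i$. This position is reached within $k$ steps, and
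$y$ is a supermartingale along the walk. Hence
$\sum_i\theta_{k,i}\,y_{k+i}\le y_0\le|g|$. Since $\lambda^2/6<2$, this
gives~\eqref{eq:contr}.

Finally, $\theta_{k,0}$ is the probability of visiting $k$. It is positive for
$k\le2$, and equals $\sum_i\pi_i\theta_{k-i,0}$ for $k\ge3$. So it is bounded away
from zero, and the last claim follows from~\eqref{eq:contr}.
\end{proof}

\subsection{Growth lemmas}
For $n\ge2$, put $\kappa(n)=\lceil\log_\lambda n\rceil$, so that
$n^\alpha\le2^{\kappa(n)}\le2n^\alpha$. Let $R(n)=n^\alpha$ in the finite case,
and $R(n)=n^\alpha\log n$ in the infinite case.

\begin{lemma}\label{l:deep}
For $\kappa=\kappa(n)$, we have $\log\gamma_{F^\kappa(\cA)}(n)=O(R(n))$.
\end{lemma}

\begin{proof}
Let $g$ have $S$-length at most $n$. It acts on $X_\kappa$ as one of fewer than
$2^{2^\kappa}$ tree automorphisms. By Lemma~\ref{l:contr},
$N_\kappa(g)=O(n^\alpha)$. So the normal forms of its sections on level $\kappa$,
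separated by commas, make a string of $O(n^\alpha)$ symbols. Each symbol is a
comma, the letter $a$, or an element of $B$. The $E$-part of such an element is a
product of some of the $E$-parts of the generators spelling~$g$, so it has length
$O(n)$ in~$E$. Thus each symbol has $O(1)$ possible values in the finite case, and
$n^{O(1)}$ in the infinite case.
\end{proof}

For lower bounds we use the substitution of Bartholdi and Erschler~\cite{BE1} on
strings in the letters $b,c,d$:
$$
\zeta(b)=bdc,\qquad\zeta(c)=bb,\qquad\zeta(d)=cc .
$$
Write $\|x\|$ for the length of a string $x$. The matrix of $\zeta$ is primitive,
with characteristic polynomial $X^3-X^2-2X-4$ and leading eigenvalue~$\lambda$.
Hence $\|\zeta^k(x)\|\le C\lambda^k\|x\|$.

Let $z_L$ be the prefix of length $L$ of the infinite fixed string
$\lim\zeta^k(b)$. As $L\to\infty$, the letter frequencies in $z_L$ tend to the
normalized Perron--Frobenius eigenvector $(\phi_b,\phi_c,\phi_d)$; this holds for
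every primitive substitution~\cite[Ch.~5]{Que}. Since
$\sum_x\phi_x\|\zeta^k(x)\|=\lambda^k$, we obtain
\begin{equation}\label{eq:PF}
\|\zeta^k(z_L)\|=(1+o(1))\,\lambda^kL\quad\text{as $L\to\infty$, uniformly in $k$.}
\end{equation}

An element of $\cA$ has \emph{shape} $x=x_1\ldots x_L$ if it is of the form
$$
a^{\epsilon}\,(x_1y_1)\,a\,(x_2y_2)\,a\cdots a\,(x_Ly_L)\,a^{\epsilon'},
\qquad y_i\in E,\quad\epsilon,\epsilon'\in\{0,1\}.
$$
We call the $y_i$ its \emph{labels}, and $(\epsilon,\epsilon')$ its \emph{ends}.

\begin{lemma}\label{l:write}
Fix $k\ge0$ and a string $x$ of length $L\ge1$. Let $g$ range over the elements of
shape $\zeta^k(x)$ with given ends. The positions of $\zeta^k(x)$ can be
partitioned into nonempty classes $I(v,i)$, where $v\in X_k$ and $1\le i\le L$,
so that the following holds. Each section $g_v$ has shape $x$, and its $i$-th
label is the product of the labels of $g$ in $I(v,i)$. Neither the ends of $g_v$
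nor the action of $g$ on $X_k$ depend on the labels.
\end{lemma}

\begin{proof}
By induction, it suffices to treat $k=1$. Up to outer factors $a$, whose sections
are trivial, $g$ is a product of $L$ pieces, one for each $\zeta(x_i)$. These
pieces and their sections are:
$$
\begin{array}{c|l|l|l|c}
x_i&\text{piece}&\text{at }0&\text{at }1&\text{action on }X_1\\ \hline
b&a(by)\,a(dy')\,a(cy'')&(byy'')&a(by')a&\text{swap}\\
c&a(by)\,a(by')&(cy)a&a(cy')&\text{trivial}\\
d&a(cy)\,a(cy')&(dy)a&a(dy')&\text{trivial}
\end{array}
$$
Thus a piece that moves $v$ to $v'$ has section $a^v(x_i\tilde y)a^{1-v'}$ at $v$,
where $\tilde y$ is the product of a nonempty set of its labels. Each label is
used in exactly one of the two sections. When consecutive sections are multiplied,
the factor between their letters is $a^{1-v'}a^{v'}=a$.
\end{proof}

So we can prescribe all $2^kL$ labels of the sections independently, by putting
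the desired label at one position of each class and $1$ at the others.

\section{Growth in products of lamplighter groups}\label{s:blocks}

\subsection{Blocks}
Let $\cP$ be a finite set of primes, and let $\ell_p$, $p\in\cP$, be positive
integers. Let $M$ be the direct sum, over $p\in\cP$, of the groups of functions
$\Z_{\ell_p}\to\Z_p$. For $j\in\Z$, let $\delta_j\in M$ be the element whose
$p$-component is the indicator of $j$ modulo~$\ell_p$. Put
$$
q=\prod_{p\in\cP}p,\qquad\psi(t)=\sum_{p\in\cP}\min(t,\ell_p)\log p .
$$
By the Chinese remainder theorem, any $L$ consecutive elements $\delta_j$ generate
a subgroup of order $e^{\psi(L)}$.

The reflections $\bar a:j\mapsto1-j$ and $\bar u:j\mapsto-j$ of $\Z$ generate a
finite group $D$ of automorphisms of~$M$. We mark $H=M\rtimes D$ by
$$
a\mapsto\bar a,\qquad u_r\mapsto\bar u,\qquad e_r\mapsto\delta_0,
$$
sending $V$ and all $E_s$ with $s\ne r$ to the identity. This is well defined,
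because $\bar u$ fixes~$\delta_0$. We call $H$ a \emph{block of type~$r$}. In the
finite case we require $\cP\subseteq\{2\}$. The empty set $\cP$ gives the trivial
block.

\begin{lemma}\label{l:block}
Let $H$ be a block of type $r$.
\begin{enumerate}
\item The elements $g$ with $|g|\le L$ have at most $4(L+1)^2q\,e^{\psi(L)}$
images in $H$.
\item An element whose shape has length $L$, and whose labels have
$E_r$-components $u_re_r^{\nu_i}$, has image
$\bigl(\sum_i\nu_i\delta_{j_i}\bigr)w$. Here $j_1,\dots,j_L$ is a monotone
sequence of consecutive integers, and both it and $w\in D$ depend only on $L$ and
the ends.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\beta^{(0)}a\beta^{(1)}\cdots a\beta^{(L')}$, where
$\beta^{(i)}\in B$ and $L'\le L$, has the form
$\bigl(\sum\nu_i\delta_{j_i}\bigr)w$. Here $j_i=w_i(0)$, and $w_i$ is the product
of the reflections preceding~$\beta^{(i)}$. Thus $j_0=0$ and $j_{i+1}=j_i\pm1$.
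So all $j_i$ lie in one of the $L+1$ intervals of $L+1$ integers containing~$0$.
Each interval allows $e^{\psi(L+1)}\le q\,e^{\psi(L)}$ sums, and $w$ has at most
$4L+2$ values. This proves~(1). In~(2) we have
$j_i=\bar a^{\epsilon}(\bar u\bar a)^{i-1}(0)$, and $\bar u\bar a$ is the
translation $j\mapsto j-1$.
\end{proof}

\subsection{The groups}
Let $H_0,H_1,\ldots$ be blocks, with data $q_k$ and $\psi_k$, such that
\begin{equation}\label{eq:q}
\log q_k=O\bigl(\sqrt{k+1}\,\bigr).
\end{equation}
In particular, $q_k\eta^k\to0$. Define
$$
\Gamma_k=\bigotimes_{j\ge k}F^j(H_j),\qquad
\Lambda_k=\log\gamma_{\Gamma_k},\qquad
P_k(t)=2^k\,\psi_k(t/\lambda^k).
$$
Our group is $\Gamma=\Gamma_0$, and it is residually finite. Note that
$\Lambda_k\ge\Lambda_{k+1}$. The next two propositions show that $P_k$ measures
the contribution of level~$k$.

\begin{prop}\label{p:upper}
We have
$$
\Lambda_0(n)\ \le\ \max_{|g|\le n}\ \sum_{k<\kappa(n)}
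P_k\bigl(\eta^{-k}N_k(g)\bigr)\ +\ O(R(n)).
$$
\end{prop}

\begin{proof}
Let $\kappa=\kappa(n)$, and let $g$ have $S$-length at most $n$. Its image in
$\Gamma$ is determined by its image in $F^\kappa(\cA)$, together with the images
of $g_v$ in $H_k$ for $v\in X_k$ and $k<\kappa$. The first of these is counted by
Lemma~\ref{l:deep}.

For $k<\kappa$ we have $\lambda^k<n$, so $N_k(g)\le C\,2^kn/\lambda^k$ by
Lemma~\ref{l:contr}. There are $\binom{N+2^k}{2^k}\le(e(1+N/2^k))^{2^k}$ vectors of
$2^k$ nonnegative integers with sum at most~$N$. Hence the vector
$(|g_v|)_{v\in X_k}$ has at most $(Cn/\lambda^k)^{2^k}$ values.

Fix these vectors for all $k<\kappa$. By Lemma~\ref{l:block}(1) and Jensen's
inequality, the number of possible images of $(g_v)_{v\in X_k}$ is at most
$$
\bigl(Cq_k\,n^2/\lambda^{2k}\bigr)^{2^k}\,
\exp\bigl(2^k\psi_k(N_k(g)/2^k)\bigr).
$$
The argument of the exponential is $P_k(\eta^{-k}N_k(g))$. The logarithms of all
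other factors add up to at most $C\sum_{k<\kappa}2^k(\kappa-k+\log q_k)$. This is
$O(R(n))$, by~\eqref{eq:q} in the infinite case, and because $q_k\le2$ in the
finite case.
\end{proof}

\begin{prop}\label{p:lower}
There is a constant $C$ such that for all $k$, $n$ and all real $t\ge0$,
$$
\Lambda_k\bigl(n+C(t+\lambda^k)\bigr)\ \ge\
\Lambda_{k+1}(n)+P_k(t)-2^{k+1}\log q_k .
$$
\end{prop}

\begin{proof}
We may assume $t>0$. Let $r$ be the type of $H_k$, let
$L=\lceil t/\lambda^k\rceil$, and let $x$ be the string of $L+2$ letters~$d$. For
each $v\in X_k$, choose integers $\nu_{v,1},\dots,\nu_{v,L}$ in $[0,q_k)$. Define
$\nu_{v,L+1}$ and $\nu_{v,L+2}$ so that the $\nu_{v,i}$ sum to zero over odd~$i$,
and also over even~$i$. Lemma~\ref{l:write} gives an element $g$ of shape
$\zeta^k(x)$, with ends $(1,0)$, whose section $g_v$ has labels
$u_re_r^{\nu_{v,i}}$. Since $q_k\eta^k$ is bounded, its $S$-length is at most
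$$
\|\zeta^k(x)\|+2q_k2^kL\ \le\ C\lambda^kL\ \le\ C(t+\lambda^k).
$$

All $B$-letters of $g_v$ lie in $\ker\chi$. So the two sections of $g_v$ are the
images under $\tau$ of the product of its odd-numbered $B$-letters and of the
product of its even-numbered ones. These do not depend on our choices. Therefore
all the elements $g$ have the same image in $F^{k+1}(\cA)$, and hence
in~$\Gamma_{k+1}$.

By Lemma~\ref{l:block}(2), the first $L$ labels of $g_v$ produce $e^{\psi_k(L)}$
different elements of~$M$. The last two add one of at most $q_k^2$ elements. So
the elements $g$ have at least $(e^{\psi_k(L)}/q_k^2)^{2^k}$ images in
$F^k(H_k)$. Take one $g$ for each image. Also take one representative $h$, of
$S$-length at most~$n$, for each element of the ball of radius $n$
in~$\Gamma_{k+1}$. The products $hg$ are distinct in $\Gamma_k$, since the
projection to $\Gamma_{k+1}$ determines~$h$. As $2^k\psi_k(L)\ge P_k(t)$, the
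result follows.
\end{proof}

\section{Proof of the Sharp Oscillation Theorem}\label{s:osc}

In this section only, marked groups are quotients of $\cG=\langle a\mid
a^2\rangle*V$, with generators $a,b,c,d$. Let $\omega=(\chi_1,\chi_2,\ldots)$ be a
sequence of nonzero characters $V\to\Z_2$. Define sections as in
Section~\ref{s:gri}, but use the rule $x\mapsto(a^{\chi_j(x)},x)$, $x\in V$, at
the $j$-th step. The group $\bG_\omega$ is the image of $\cG$ under the resulting
action on the tree. It has intermediate growth exactly when $\omega$ is not
eventually constant~\cite{Gri1}, which we now assume.

\begin{lemma}\label{l:cover}
For every $r$, there is a marked group $W$ of exponential growth that is
residually a finite $2$-group, and satisfies all relations of $\bG_\omega$ of
length at most~$2r$.
\end{lemma}

\begin{proof}
Take $k$ with $2^k\ge2r$. Let $W$ be the image of $\cG$ in $\cG\wr_{X_k}T$, where
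$T$ is the automorphism group of the binary tree of depth~$k$. The group $\cG$ has
a nonabelian free normal subgroup of index~$8$, so it is residually a finite
$2$-group. Since $T$ is a finite $2$-group, the same holds for~$W$.

At the $j$-th step, the sections of $x\in V$ and of $axa$ at the vertex $1$ are $x$
and~$a^{\chi_j(x)}$. Hence taking the section at $1^k$ maps the stabilizer of
$1^k$ in $W$ onto~$\cG$. This stabilizer has finite index, so $W$ has exponential
growth.

The first-level sections of a reduced word of length $\ell$ have length at most
$\lceil\ell/2\rceil$. So the sections on level $k$ of a relation of length at most
$2^k$ lie in $\{1,a,b,c,d\}$, and they act trivially on their subtrees. As $\omega$
is not eventually constant, $a,b,c,d$ all act nontrivially there. Thus these
sections equal $1$, and the relation holds in~$W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:osc}]
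Choose $n_0$ such that $\gamma_\omega(n)\le f(n)$ for $n\ge n_0$. Call a marked
group \emph{small} if its growth function is at most $f(n)$ for all $n\ge n_0$.
Starting with $\Delta_0=\bG_\omega$, we construct integers
$n_0<r_1<n_1<r_2<\cdots$ and small marked groups $\Delta_i$, such that:
\begin{itemize}
\item $\Delta_i$ maps onto $\Delta_{i-1}$ with finite kernel, and these two
groups have the same relations of length at most $2r_i$;
\item $\gamma_{\Delta_{i-1}}(r_i)<g(r_i)$ and $\gamma_{\Delta_i}(n_i)>f(n_i)/2$.
\end{itemize}

Suppose that $\Delta_{i-1}$ and $n_{i-1}$ are given. The ratio
$\gamma_{\Delta_{i-1}}/\gamma_\omega$ is bounded, so there is $r_i>n_{i-1}$ with
$\gamma_{\Delta_{i-1}}(r_i)<g(r_i)$. Let $W$ be given by Lemma~\ref{l:cover} for
$r=r_i$. Since $f$ is subexponential, $W$ is not small. Neither is a finite
$2$-group quotient $U$ of $W$ into which a large enough ball injects. A chief
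series of $U$ gives marked epimorphisms
$$
U=U_s\to U_{s-1}\to\cdots\to U_0=1,
$$
each with kernel of order~$2$.

Consider the groups $\Delta_{i-1}\otimes U_j$. A relation of $\Delta_{i-1}$ of
length at most $2r_i$ holds in $\bG_\omega$, hence in $W$, and hence in all these
groups. The one with $j=0$ is small, and the one with $j=s$ is not. Let $j$ be
least such that $\Delta_{i-1}\otimes U_j$ is not small, and let $n_i\ge n_0$ be a
radius at which its growth exceeds~$f$. Necessarily $n_i>r_i$. Put
$\Delta_i=\Delta_{i-1}\otimes U_{j-1}$. This group is small. The kernel of
$\Delta_{i-1}\otimes U_j\to\Delta_i$ has order at most $2$, so
$\gamma_{\Delta_i}(n_i)>f(n_i)/2$. This completes the inductive step.

The group $\bigotimes_i\Delta_i$ maps onto $\bG_\omega$, and its growth function
agrees with $\gamma_{\Delta_{i-1}}$ on $[0,r_i]$ for every~$i$. All four claims
follow.
\end{proof}

\section{Proof of the Concavity Theorem}\label{s:conc}

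\subsection{Concavity is necessary}
Ruzsa's triangle inequality states that $|A|\,|XY|\le|XA^{-1}|\,|AY|$ for finite
subsets of a group (see~\cite{Tao}). To see it, fix a factorization $xy$ of each
element of $XY$, and observe that $(h,xy)\mapsto(xh^{-1},hy)$ is injective.

Put $\Lambda=\log\gamma_\Gamma^S$, and let $A,X,Y$ be the balls of radii $r$,
$(j-1)r$ and $2r$. We obtain
$$
\Lambda((j+1)r)-\Lambda(jr)\ \le\ \Lambda(3r)-\Lambda(r)
\qquad\text{for all }j,r\ge1 .
$$
Summing over $j$ and using monotonicity gives, for all integers $t\ge0$,
$$
\Lambda(t)\ \le\ \Lambda(r)+\frac tr\,\bigl(\Lambda(3r)-\Lambda(r)\bigr).
$$
Also $\Lambda(t)\le t\Lambda(1)$. Let $\ph$ be the infimum of all these affine
functions of~$t$. It is a profile, and $\Lambda(r)\le\ph(r)\le\Lambda(3r)$. This
proves Theorem~\ref{t:conc}(1).\qed

\subsection{Concavity is sufficient}
We work in the finite case. Put $\tilde\ph(t)=\ph(t)+t^\alpha$, and let
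$$
s_j=2^{-j}\bigl(\tilde\ph(2^{j+1})-\tilde\ph(2^j)\bigr).
$$
These slopes decrease to $0$, and $s_j\ge(2^\alpha-1)2^{j(\alpha-1)}$. Fix $j_0$
with $s_{j_0}\le1$, and consider only $j\ge j_0$. Define $k(j)\ge0$ by
$\eta^{k(j)+1}<s_j\le\eta^{k(j)}$. The sequence $k(j)$ is nondecreasing and
unbounded. Since $\eta=\lambda^{\alpha-1}$, we have $\lambda^{k(j)}\le C2^j$.

Let $w_k=\sum_{k(j)=k}2^js_j$. If $w_k=0$, let $H_k$ be trivial. Otherwise, let
$H_k$ be the block with $\cP=\{2\}$ and $\ell_2=\lceil w_k/(2^k\log2)\rceil+2$, so
that
$$
P_k(t)=\min(\eta^kt,\,2^k\ell_2)\,\log2 .
$$

\emph{Lower bound.} Fix $J>j_0$. For each $k$ of the form $k(j)$ with $j<J$, let
$j_k$ be the largest such~$j$. Let $w_k'\le w_k$ be the sum of $2^js_j$ over all
such~$j$. Then $w_k'\le\eta^k2^{j_k+1}$, so
$$
t_k:=\eta^{-k}w_k'/\log2+2\lambda^k\le C2^{j_k},\qquad
P_k(t_k)=w_k'+2^{k+1}\log2 .
$$
Apply Proposition~\ref{p:lower} with $t=t_k$ to these levels, in decreasing order.
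The $j_k$ are distinct and less than $J$, so the radii add up to at most $C2^J$.
For large $J$ we get
$$
\Lambda_0(C2^J)\ \ge\ \sum_kw_k'\ =\ \tilde\ph(2^J)-\tilde\ph(2^{j_0})\ \ge\ \ph(2^J).
$$

\emph{Upper bound.} Fix $J\ge j_0$, and split the sum in
Proposition~\ref{p:upper} at $k(J)$. For $k<k(J)$ we use $P_k\le w_k+3\cdot2^k$.
These levels contribute at most $\tilde\ph(2^J)+O(n^\alpha)$. For
$k(J)\le k<\kappa(n)$, we use
$P_k(\eta^{-k}N_k(g))\le N_k(g)\le C\eta^kn$. These levels contribute at most
$C_1s_Jn$, with $C_1$ independent of $J$ and~$n$. Now take the least $J$ with
$2^J\ge C_1n$. Then
$$
\Lambda_0(n)\ \le\ \tilde\ph(2^J)+2^Js_J+O(n^\alpha)
\ =\ \tilde\ph(2^{J+1})+O(n^\alpha)\ \le\ \ph(Cn)+Cn^\alpha .
$$
This proves Theorem~\ref{t:conc}(2).\qed

\begin{proof}[Proof of Corollary~\ref{c:char}]
Necessity is Theorem~\ref{t:conc}(1). Conversely, let $f\sim e^\ph$. If $\ph$ is
not sublinear, then $f\sim e^n$, and a free group will do. Otherwise take $\Gamma$
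from Theorem~\ref{t:conc}(2). For large $n$ we have $f(n)\le\gamma_\Gamma(Cn)$ and
$\gamma_\Gamma(n)\le e^{Cn^\alpha}f(Cn)$. A bounded number of applications
of~\eqref{eq:ast} absorbs the factor~$e^{Cn^\alpha}$.
\end{proof}

\section{Control of the constant}\label{s:control}

From now on we work in the infinite case, and $\ph$ is as in the Main Theorem.
Thus $R(n)=o(\ph(n))$. The function $\ph'$ is positive and nonincreasing, and it
tends to~$0$.

\subsection{Slicing the profile}
For $m\ge m_0$, put
$$
k_m=\lfloor m\log\log m\rfloor,\qquad\sigma_m=\sqrt{k_m}\;\eta^{k_m}.
$$
Since $k_{m+1}-k_m=\log\log m+O(1)$, we have
\begin{equation}\label{eq:sigma}
\sigma_{m+1}=o(\sigma_m)\qquad\text{and}\qquad\eta^{k_m}\log k_m=o(\sigma_{m+1}).
\end{equation}
Choose $m_0$ so large that $k_{m+1}\ge k_m+3$ and $\sigma_{m+1}<\sigma_m$ for all
$m\ge m_0$. The levels $k_m$, $k_m+1$, $k_m+2$ form the $m$-th \emph{triple}. This
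triple will be responsible for the slopes of $\ph$ between $\sigma_{m+1}$
and~$\sigma_m$. Accordingly, define
$$
\ph_m(t)=\int_0^t\bigl[\min(\ph'(s),\sigma_m)-\min(\ph'(s),\sigma_{m+1})\bigr]\,ds .
$$
Each $\ph_m$ is an eventually constant profile, and
\begin{equation}\label{eq:slices}
\sum_{m\ge m_0}\ph_m=\ph+O(1),\qquad\sum_{j\ge m}\ph_j'\le\sigma_m .
\end{equation}
For $t>0$, let $m(t)$ be the least $m\ge m_0$ with $\sigma_{m+1}<\ph'(t)$. The
function $m(t)$ is nondecreasing and unbounded. If $m<m(t)$, then $\ph_m$ is
constant on $[t,\infty)$.

\subsection{Choice of the blocks}
Levels outside the triples get the trivial block. Let $k=k_m+i$ with
$i\in\{0,1,2\}$, and write $\theta=\theta_{k_m,i}$ for the weight from
Lemma~\ref{l:contr}. Let $\vartheta(x)=\sum_{p\le x}\log p$. For each prime $p$,
let $\xi_p$ be the length of the bounded interval
$$
\bigl\{\,t>0\ :\ \theta\,\ph_m'(t)\ge\eta^k\vartheta(p)\,\bigr\}.
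$$
Let $H_k$ be the block of type $3m+i\bmod6$, with
$$
\cP=\{p:\xi_p>0\},\qquad\ell_p=\lceil\xi_p/\lambda^k\rceil .
$$
The six levels of two consecutive triples have six different types. The set $\cP$
is an initial segment of the primes, and $\log q_k\le\sigma_m\eta^{-k}=O(\sqrt k)$.
So~\eqref{eq:q} holds, and Section~\ref{s:blocks} gives us a group~$\Gamma$.

It is convenient to undo the rounding in $\ell_p$. Define the profiles
$$
Q_k(t)=\eta^k\sum_{p\in\cP}\min(t,\xi_p)\log p,\qquad
\Phi_m=Q_{k_m}+Q_{k_m+1}+Q_{k_m+2}.
$$
Replacing $\xi_p$ by $\lambda^k\ell_p$ in $Q_k$ gives $P_k$. Hence
\begin{equation}\label{eq:PQ}
Q_k\ \le\ P_k\ \le\ Q_k+2^k\log q_k .
\end{equation}

\begin{lemma}\label{l:approx}
We have $Q_{k_m+i}\le\theta_{k_m,i}\,\ph_m$. The functions $\ph_m-\Phi_m$ are
nondecreasing, and $\sum_m(\ph_m-\Phi_m)(n)=o(\ph(n))$.
\end{lemma}

\begin{proof}
For almost every $t$, the slope $Q_k'(t)$ is the largest of the numbers $0$ and
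$\eta^k\vartheta(p)$ that does not exceed $\theta\ph_m'(t)$. This gives the first
two claims.

By Chebyshev's bound $\vartheta(x)\ge x/C$ for $x\ge2$, the first prime with
$\eta^k\vartheta(p)>\sigma_m$ is $O(\sqrt k)$. So
$\theta\ph_m'-Q_k'\le C\eta^k\log k$ almost everywhere. Both slopes vanish at $t$
if $m<m(t)$. By~\eqref{eq:sigma},
$$
\sum_m(\ph_m-\Phi_m)'(t)\ \le\ C\sum_{m\ge m(t)}\eta^{k_m}\log k_m
\ =\ o(\sigma_{m(t)+1})\ =\ o(\ph'(t)).
$$
The left side is bounded and $\ph$ is unbounded, so integration gives the last
claim.
\end{proof}

\subsection{The two bounds}
The lower bound is the following lemma, proved in the next section.

\begin{lemma}[Main Lemma]\label{l:main}
There is a constant $C$ such that, for every fixed $0<\ep<1$,
$$
\Lambda_0\bigl((1+C\ep)\,n\bigr)\ \ge\ (1-o(1))\,\ph(n)\qquad\text{as }n\to\infty .
$$
\end{lemma}

\begin{proof}[Proof of the Main Theorem]
Let $|g|\le n$. Use Lemma~\ref{l:approx}, then the concavity of $\ph_m$ together
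with~\eqref{eq:contr}, and then $\ph_m'\le\sigma_m$:
\begin{align*}
\sum_{i=0}^2Q_{k_m+i}\bigl(\eta^{-(k_m+i)}N_{k_m+i}(g)\bigr)
&\le\sum_{i=0}^2\theta_{k_m,i}\,\ph_m\bigl(\eta^{-(k_m+i)}N_{k_m+i}(g)\bigr)\\
&\le\ph_m\bigl(n+2\lambda^{k_m}\bigr)\ \le\ \ph_m(n)+2\sqrt{k_m}\;2^{k_m}.
\end{align*}
Sum this over the triples with $k_m<\kappa(n)$. The error terms here and
in~\eqref{eq:PQ} add up to $O(n^\alpha\sqrt{\log n})$. By
Proposition~\ref{p:upper} and~\eqref{eq:slices},
$$
\Lambda_0(n)\ \le\ \ph(n)+O(n^\alpha\log n)\ =\ (1+o(1))\,\ph(n).
$$

In the other direction, concavity gives $\ph(sn)\ge s\,\ph(n)$ for $0\le s\le1$.
So the Main Lemma implies $\liminf\Lambda_0(n)/\ph(n)\ge1/(1+C\ep)$. Now let
$\ep\to0$.
\end{proof}

\section{Proof of Main Lemma~\ref{l:main}}\label{s:lemma}

\subsection{Outline}
Fix $\ep$, and put $\mu=m(\ep n)$. We serve the triples $\mu$ and $\mu+1$
simultaneously, by a single word of length about~$n$. Then we serve the earlier
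triples one level at a time, at total cost $O(\ep n)$. Finally, we check that what
is left out is negligible.

Call a level $k$ of a triple \emph{low} if $\lambda^k\le n/\log n$. Since
$Q_k(n)\le n\eta^k\log q_k$, summing geometric series gives
\begin{equation}\label{eq:low}
\begin{gathered}
\sum_{k\text{ low}}\lambda^k=o(n),\qquad
\sum_{k\text{ low}}2^k\log q_k=O\bigl(n^\alpha\sqrt{\log n}\bigr)=o(\ph(n)),\\
\sum_{k\text{ not low}}Q_k(n)=O\bigl(n^\alpha(\log n)^{3/2-\alpha}\bigr)=o(\ph(n)).
\end{gathered}
\end{equation}

\subsection{The two active triples}
Let $K$ be the set of low levels in the triples $\mu$ and $\mu+1$. We claim that
\begin{equation}\label{eq:active}
\Lambda_{k_\mu}\bigl(n+o(n)\bigr)\ \ge\ (1-o(1))\sum_{k\in K}Q_k(n).
\end{equation}
We may assume $K\ne\varnothing$. Let $k^*=\max K$, and take the largest $L$ for
which the string $x=\zeta^{k^*}(z_L)$ has length at most~$n$. The image of one
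letter under $\zeta^{k^*}$ has length $O(n/\log n)$. So $L\to\infty$ and
$\|x\|=(1-o(1))n$. For each $k\in K$, the string $\zeta^{k^*-k}(z_L)$ is a prefix
$z_{L_k}$ with $L_k\ge L$. Thus $x=\zeta^k(z_{L_k})$, and~\eqref{eq:PF} gives
$$
\lambda^kL_k=(1+o(1))\,n .
$$

Consider elements $g$ of shape $x$ with ends $(1,0)$. The levels in $K$ have
different types, and a block of type $r$ sees only the $E_r$-components of the
labels. So we may choose these components separately for each $k\in K$. For a level
$k$ of type $r$, use Lemma~\ref{l:write} to make the $E_r$-component of the $i$-th
label of $g_v$ equal to $u_re_r^{\nu_{v,i}}$. Here $v\in X_k$, $1\le i\le L_k$, and
the integers $\nu_{v,i}\in[0,q_k)$ are arbitrary. Leave the components of unused
types trivial.

By Lemma~\ref{l:block}(2), the logarithm of the number of resulting images in
$\Gamma_{k_\mu}$ is at least
$$
\sum_{k\in K}2^k\psi_k(L_k)\ =\ \sum_{k\in K}P_k(\lambda^kL_k)
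\ \ge\ (1-o(1))\sum_{k\in K}Q_k(n),
$$
where we used~\eqref{eq:PQ} and the concavity of $Q_k$. The $S$-length of $g$ is at
most
$$
\|x\|+\sum_{k\in K}q_k2^kL_k\ \le\ n+Cn\sum_{k\in K}q_k\eta^k\ =\ n+o(n),
$$
because $|K|\le6$ and $\min K\ge k_\mu\to\infty$. This proves~\eqref{eq:active}.

\subsection{The earlier triples}
Put $t_j=2^{-j}\ep n$ for $0\le j\le J$, where $1\le t_J<2$. Let $\mu_j=m(t_j)$, so
that $\mu=\mu_0\ge\mu_1\ge\cdots$. We allot a time $T_m$ to each triple:
\begin{itemize}
\item $T_\mu=T_{\mu+1}=n$;
\item if $m<\mu$ and $m\in\{\mu_j,\mu_j+1\}$ for some $j$, then $T_m=2t_j$ for the
least such $j$, which is at least $1$;
\item $T_m=0$ in all other cases.
\end{itemize}
Each $j$ is used at most twice, so $\sum_{m<\mu}T_m\le4\ep n$. Also $T_m\le n$ for
all~$m$.

Starting from~\eqref{eq:active}, apply Proposition~\ref{p:lower} to the low levels
of the triples $m<\mu$, in decreasing order, with $t=T_m$. By~\eqref{eq:PQ}
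and~\eqref{eq:low}, we obtain
$$
\Lambda_0\bigl((1+C\ep)n\bigr)\ \ge\ (1-o(1))\sum_m\Phi_m(T_m)-o(\ph(n)),
$$
with $C$ independent of $\ep$. Since $T_m\le n$, Lemma~\ref{l:approx} allows us to
replace $\Phi_m$ by $\ph_m$ here. In view of~\eqref{eq:slices}, it remains to show
that
\begin{equation}\label{eq:loss}
\sum_m\bigl(\ph_m(n)-\ph_m(T_m)\bigr)\ =\
\int_0^n\ \sum_{m:\,T_m<t}\ph_m'(t)\,dt
\end{equation}
is $o(\ph(n))$.

\subsection{The remainder}
Put $\rho(t)=\sigma_{m(t)+2}/\sigma_{m(t)+1}$. Then $\rho\le1$, and $\rho(t)\to0$
as $t\to\infty$ by~\eqref{eq:sigma}.

Let $1\le j\le J$ and $t_j<t<2t_j$. The terms of the integrand with $m<\mu_j$
vanish. The terms with $m=\mu_j$ and $m=\mu_j+1$ are absent, since for them
$T_m\ge2t_j$. By~\eqref{eq:slices}, the integrand is therefore at most
$\sigma_{\mu_j+2}\le\rho(t_j)\ph'(t_j)$. In the same way, it is at most
$\rho(\ep n)\ph'(\ep n)$ on $(\ep n,n)$. The interval $(0,t_J)$
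contributes~$O(1)$.

Concavity gives $n\ph'(\ep n)\le\ph(n)/\ep$ and
$t_j\ph'(t_j)\le2\bigl(\ph(t_j)-\ph(t_j/2)\bigr)$. Hence~\eqref{eq:loss} is at most
$$
O(1)\ +\ \frac{\rho(\ep n)}{\ep}\,\ph(n)\ +\
2\sum_{j=1}^J\rho(t_j)\bigl(\ph(t_j)-\ph(t_j/2)\bigr).
$$
The first two terms are $o(\ph(n))$. For every fixed $A$, telescoping bounds the
last sum by $\ph(A)+\ph(n)\sup_{t\ge A}\rho(t)$. So it is $o(\ph(n))$ as well. This
completes the proof.\qed

\section{Historical remarks and open problems}\label{s:fin}

\subsection{}
The functors $F^k$ and their diagonal products are those of Kassabov and
Pak~\cite{KP}. The extra generators carried along the spine, and the
substitution~$\zeta$, come from Bartholdi and Erschler~\cite{BE1}.

The closest predecessor of this paper is Zheng's~\cite{Zhe}. She combined these
two constructions, controlled each level by counting traverses, and tuned the
finite groups to follow a given function. That way of approximating a function by
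a diagonal product goes back to Brieussel and Zheng~\cite{BrZ}. The groups of
Section~\ref{s:conc} are of the same kind as hers. What we add there is an
accounting in which an exhausted level costs only an additive error. The new
ingredients of the Main Theorem are the weighted triples, the lamps of many prime
orders, and the scheduling argument of Section~\ref{s:lemma}.

\subsection{}
Inequality~\eqref{eq:three} is a form of Bartholdi's contraction
estimate~\cite{Bar}. Counting arguments of this kind, phrased in terms of
traverses, are used in~\cite{BNZ}. Producing oscillation by approximating
$\bG_\omega$ with groups of exponential growth is an idea of
Grigorchuk~\cite{Gri1}, and the last paragraph of the proof of
Lemma~\ref{l:cover} follows~\cite[\S5]{KP}. The factor $2$ in
Theorem~\ref{t:osc} comes from stopping along a chief series.

\subsection{}
Theorem~\ref{t:conc}(1) rests on the standard fact that small tripling controls
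all higher powers of a set~\cite{Tao}. It may be known to experts, although we have
not seen it stated. A question about exact log-concavity is raised by
Gournay~\cite[Question~6.9]{Gou}.

By a theorem of Bartholdi and Smoktunowicz~\cite{BS} (see~\cite[\S1.3]{BE2}), the
function of Example~\ref{ex:stairs} is equivalent to the growth function of a
semigroup. So groups and semigroups have different growth types even far
above~$e^{n^\alpha}$.

\subsection{}
Our results do not produce growth slower than that of the first Grigorchuk group,
and they say nothing about the Gap Conjecture~\cite{Gri2}. Lowering the exponent
in~\eqref{eq:ast} to some $\beta<\alpha$ would require a group of
growth~$e^{n^\beta}$.

The Main Theorem misses the range between $n^\alpha$ and $n^\alpha\log n$, because
we use generators $e_r$ of infinite order. Does it hold whenever
$\ph(n)/n^\alpha\to\infty$?

\subsection{}
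A statement as precise as the Main Theorem has to refer to a generating set. For
the groups of Corollary~\ref{c:exact} with $A_-=A_+$, does
$\lim n^{-\beta}\log\gamma_\Gamma^{S'}(n)$ exist for every finite generating
set~$S'$? In the other direction, is the logarithm of every growth function equal
to $(1+o(1))\ph(n)$ for some profile~$\ph$? If so, the Main Theorem is a complete
description in its range.

\begin{thebibliography}{BNZ}

\bibitem[Bar]{Bar}
L.~Bartholdi, The growth of Grigorchuk's torsion group,
\emph{Int. Math. Res. Not.} (1998), no.~20, 1049--1054.

\bibitem[BE1]{BE1}
L.~Bartholdi and A.~Erschler, Growth of permutational extensions,
\emph{Invent. Math.} \textbf{189} (2012), 431--455.

\bibitem[BE2]{BE2}
L.~Bartholdi and A.~Erschler, Groups of given intermediate word growth,
\emph{Ann. Inst. Fourier} \textbf{64} (2014), 2003--2036; {\tt arXiv:1110.3650}.

\bibitem[BNZ]{BNZ}
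L.~Bartholdi, V.~Nekrashevych and T.~Zheng, Growth of groups with linear Schreier
graphs, preprint (2022).

\bibitem[BS]{BS}
L.~Bartholdi and A.~Smoktunowicz, Images of Golod--Shafarevich algebras with small
growth, \emph{Q. J. Math.} \textbf{65} (2014), 421--438.

\bibitem[Bri]{Bri}
J.~Brieussel, Growth behaviors in the range $e^{r^\alpha}$, {\tt arXiv:1107.1632}.

\bibitem[BrZ]{BrZ}
J.~Brieussel and T.~Zheng, Speed of random walks, isoperimetry and compression of
finitely generated groups, \emph{Ann. Math.} \textbf{193} (2021), 1--105.

\bibitem[EZ]{EZ}
A.~Erschler and T.~Zheng, Growth of periodic Grigorchuk groups,
\emph{Invent. Math.} \textbf{219} (2020), 1069--1155.

\bibitem[Gou]{Gou}
A.~Gournay, Entropy, isoperimetry and the total variation profile of random walks,
{\tt arXiv:2610.16834}.

\bibitem[Gri1]{Gri1}
R.~I.~Grigorchuk, Degrees of growth of finitely generated groups and the theory of
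invariant means, \emph{Math. USSR-Izv.} \textbf{25} (1985), 259--300.

\bibitem[Gri2]{Gri2}
R.~I.~Grigorchuk, On the reduction of GAP Conjecture to certain classes of groups
and around, {\tt arXiv:2611.16279}.

\bibitem[KP]{KP}
M.~Kassabov and I.~Pak, Groups of oscillating intermediate growth,
\emph{Ann. Math.} \textbf{177} (2013), 1113--1145; {\tt arXiv:1108.0262}.

\bibitem[Que]{Que}
M.~Queff\'elec, \emph{Substitution dynamical systems: spectral analysis},
Lecture Notes in Math. \textbf{1294}, Springer, Berlin, 1987.

\bibitem[Tao]{Tao}
T.~Tao, Product set estimates for non-commutative groups,
\emph{Combinatorica} \textbf{28} (2008), 547--594.

\bibitem[Zhe]{Zhe}
T.~Zheng, On FC-central extensions of groups of intermediate growth,
{\tt arXiv:2001.07814}.

\end{thebibliography}
\end{document}
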